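\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\T}{{\bf T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}
\begin{document}

\title{\bf The Langmuir cascade and polynomial growth of solutions of the 1D Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Outside the energy space, the known bounds for global solutions of the Zakharov system on the line grow in time. We show that growth really occurs. For all $k\ge0$, $l\ge-1/2$ with $l\ne k-1$ there are solutions with arbitrarily small data whose $H^k\times H^l$-norm exceeds a positive power of $t$ for all large $t$. In $H^s\times L^2$ the optimal growth exponent is comparable to $1-s$ as $s\to1$. The proof constructs a Langmuir cascade, a long chain of resonant three-wave decays, and controls it by a discrete modulated energy.
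\end{abstract}

\setcounter{section}{-1}
\section{Introduction}
We study the long time behaviour of the Zakharov system on the real line,
$$ iu_t+u_{xx}=nu\ ,\qquad n_{tt}-n_{xx}=(|u|^2)_{xx}\ , $$
for a complex Langmuir field $u$ and a real ion density $n$. Splitting $n=n_++n_-$ into a right and a left moving part, we write it as
\begin{equation}\label{Z}
iu_t+u_{xx}=nu\ ,\qquad (\partial_t\pm\partial_x)n_\pm=\mp\tfrac12(|u|^2)_x\ ,
\end{equation}
so that $n_t=-(n_+-n_-)_x$. The unknown $U=(u,n_+,n_-)$ is taken in
$$ H^{k,l}:=H^k\times H^l\times H^l\ ,\qquad k\ge0\ ,\ l\ge-1/2\ . $$
For $l=0$ this means $(u,n,n_t)\in H^k\times L^2\times\dot H^{-1}$. The linear flow is isometric on $H^{k,l}$, so any growth of the norm is a nonlinear effect.

Our main result (Theorem \ref{main}) states that for every $l\ne k-1$ there are $\gamma>0$ and a dense set of data in $H^{k,l}$ whose solutions remain in $H^{k,l}$ and satisfy, for all large $t$,
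$$ \|n(t)\|_{H^l}>t^\gamma\quad\mbox{if }l>k-1\ ,\qquad\qquad \|u(t)\|_{H^k}>t^\gamma\quad\mbox{if }l<k-1\ . $$
For generic data the same holds along a sequence of times. The line $l=k-1$ contains the energy space $H^{1,0}$, where all solutions are bounded by conservation of mass and energy.

Local well-posedness for $-1/2<k-l\le1$, $2k\ge l+1/2\ge0$ is due to Ginibre, Tsutsumi and Velo \cite{GTV}. A larger range, which includes pairs with $l<k-1$, is treated in \cite{S}. Using Bourgain's method \cite{B}, Pecher \cite{P1} proved global well-posedness in $H^{s,0}$ for $9/10<s<1$, with the bound
\begin{equation}\label{Pe}
\|n(t)\|_{L^2}+\|n_t(t)\|_{\dot H^{-1}}\le C\Big(1+t^{\frac{1-s}{5s-9/2}+}\Big)\ .
\end{equation}
He later treated $H^{s,s-1}$, $s>5/6$ \cite{P2}. Colliander, Holmer and Tzirakis \cite{CHT} reached $H^{0,-1/2}$, with an exponential bound. One may ask whether such growing bounds merely reflect the iteration used to prove them. Our theorem shows that they cannot be replaced by uniform or logarithmic ones in $H^{s,0}$ or in $H^{0,-1/2}$. Moreover the exponent in (\ref{Pe}) has the correct order as $s\to1$ (Theorem \ref{cor}).\\
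Upper bounds above the energy space were given in \cite{CS} for the plane, where the question of lower bounds is raised, and in \cite{ET} for the circle. A single resonant three-wave interaction was used by Holmer \cite{H} to prove norm inflation on the line, and by Wang \cite{W} to produce blow-up on the two-dimensional torus. Both results lie outside the range of local well-posedness. Inside this range we know of no earlier example of a solution on the line which is unbounded in $H^{k,l}$.

The mechanism is the Langmuir cascade of plasma physics (see \cite{Z}, and \cite{SF} for simulations). A Langmuir wave with wave number $j$ decays into one with wave number $-(j-1)$ and a sound wave with wave number $2j-1$, and the process repeats. If a mass $\mu$ at frequency $N$ makes $J$ such steps, it creates sound with $\|n\|_{H^l}^2\sim J\mu N^{2l+1}$, whereas $\|u\|_{H^k}^2\sim\mu N^{2k}$. For $l\le k-1/2$ a bounded number of steps is therefore useless, and near the energy space almost $N$ steps are needed. Gronwall's inequality then loses factors exponential in a power of $N$. The main point of the proof is to avoid this loss. We let the cascade run as a rarefaction wave in the wave number and find a modulated energy which grows only polynomially along it. For $l<k-1$ we use the reverse process, in which the Langmuir wave absorbs sound and is accelerated.\\
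The reduction to a resonant system follows the strategy of \cite{CKSTT} for the cubic Schr\"odinger equation; see also \cite{GK},\cite{HPTV},\cite{C}. The modulated energy is in the spirit of \cite{Br}. Cubic corrections of the energy as in section 1 were used for the Zakharov system in \cite{K}, and time dependent exponential weights go back to \cite{FT}.

In section 1 we prove Sobolev and analytic bounds for small solutions on a long time interval. They are used in section 2 to show that a long wave train on the line agrees, in its middle part, with a periodic solution up to an exponentially small error. Section 3 reduces the periodic problem to a lattice system, and section 4 constructs the cascade for that system. In section 5 infinitely many wave trains are superposed.

The following facts from the Cauchy theory are used. Here $D=-i\partial_x$ and $\T=\R/2\pi{\bf Z}$.
\begin{itemize}
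\item[(F1)] On $\R$ the problem is globally well-posed for $(u,n,n_t)\in L^2\times H^{-1/2}\times H^{-3/2}$, with continuous dependence on the data \cite{CHT}.
\item[(F2)] On $\R$, data in $H^\infty$ give global solutions in $H^\infty$. On bounded time intervals their Sobolev norms are bounded in terms of those of the data \cite{SS},\cite{OT},\cite{GTV}.
\item[(F3)] On $\R$ and on $\T$, for $r\ge0$ and integers $m\ge3$, (\ref{Z}) is locally solvable in $e^{-r|D|}H^{m,m-1}$ on an interval depending only on the norm of the data. Higher Sobolev regularity persists.
\end{itemize}
(F3) follows by the device of \cite{OT}. One takes $v=u_t$ and $n_\pm$ as unknowns, puts $u=u_0+\int_0^tv$, and solves $iv_t+v_{xx}=nv-(n_+-n_-)_xu$. In the wave equations $u$ is replaced by $(1-\partial_x^2)^{-1}(iv+(1-n)u)$. No derivative is lost, and the contraction principle applies because $e^{-r|D|}H^j$, $j\ge1$, is an algebra with tame product estimates.

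We fix an integer $m\ge\max(100,k+3,l+3)$. With a large integer $N$ we put
$$ \ep=N^{-p}\ ,\qquad T=N/\ep\ ,\qquad L=\ep^{-6/5}\ ,\qquad h=\ep^{-1/8}\ . $$
The symbol $\ep^{a-}$ stands for $N^C\ep^a$, where $C\ge0$ depends only on $m$, as do the constants in $\lesssim$. The exponent $p$ is chosen large, depending only on $m$, so that all these factors $N^C$ are at most $\ep^{-1/1000}$. Finally $N$ is taken large. The growing part of the norm is denoted by
$$ {\cal G}(U):=\|n\|_{H^l}\quad\mbox{if }l>k-1\ ,\qquad {\cal G}(U):=\|u\|_{H^k}\quad\mbox{if }l<k-1\ . $$

\section{Energy bounds on a long time interval}
In this section $x\in\R$ or $x\in\T$. In the second case integrals over frequencies are sums. We assume
\begin{equation}\label{data}
\|e^{|D|/N}U(0)\|_{H^{m,m-1}}\le Y\ ,\qquad Y=\ep^{\frac25-}\ \mbox{ on }\R\ ,\qquad Y=\ep^{1-}\ \mbox{ on }\T\ .
\end{equation}
Put $K=\xi_1-\xi_2$, $S=\xi_1+\xi_2$ and $\Pi_\pm=\overline{\hat u(\xi_1)}\,\hat u(\xi_2)\,\hat n_\pm(K)$. Factors $2\pi$ are absorbed in the measure. For real even $f,g$ and real $b_\pm(\xi_1,\xi_2)$ let
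$$ {\cal E}=\int f|\hat u|^2+\sum_\pm\int g|\hat n_\pm|^2+\sum_\pm\re\iint b_\pm\Pi_\pm\ . $$
If the symbols do not depend on $t$, then (\ref{Z}) and $\xi_1^2-\xi_2^2\mp K=K(S\mp1)$ give
\begin{equation}\label{id}
{\cal E}'=\sum_\pm\im\iint\Big[f(\xi_1)-f(\xi_2)\mp Kg(K)-K(S\mp1)b_\pm\Big]\Pi_\pm+Q\ .
\end{equation}
The quartic term $Q$ is obtained from the cubic part of $\cal E$ by replacing one factor $u$ by $-inu$, or $n_\pm$ by $\mp\frac12(|u|^2)_x$.

\begin{lemma}\label{L1}
Under (\ref{data}) the solution exists on $[0,T]$, and
$$ \sup_{0\le t\le T}\|U(t)\|_{H^{m,m-1}}\lesssim Y\ ,\qquad \int_0^T\|u\|_{W^{m-1,\infty}}^2\,dt\le1\ . $$
\end{lemma}
{\bf Proof:} Take $f=\xi^{2m}$. Then
$$ \varphi(S,K):=\frac{f(\xi_1)-f(\xi_2)}K=\frac{(S+K)^{2m}-(S-K)^{2m}}{4^mK} $$
is a polynomial of degree $2m-1$ which is odd in $S$, and $g(K):=\varphi(1,K)$ is comparable to $\langle K\rangle^{2m-2}$. The bracket in (\ref{id}) vanishes for
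$$ b_\pm=\frac{\varphi(S,K)-\varphi(\pm1,K)}{S\mp1}\ , $$
a polynomial of degree $\le2m-2$. Hence ${\cal E}+\|u\|_2^2\sim\|U\|_{H^{m,m-1}}^2$ as long as this norm is small.

The term $Q$ consists of integrals of products of type $n_\pm nu\bar u$ with at most $2m-2$ derivatives, and of type $u\bar uu\bar u$ with at most $2m-1$ derivatives. After integrations by parts each factor carries at most $m-1$ derivatives, except for possibly one factor $u$ or $\bar u$ with $m$ derivatives in the second type. Thus
\begin{equation}\label{gr}
|({\cal E}+\|u\|_2^2)'|\lesssim\|u\|_{W^{m-1,\infty}}^2\|U\|_{H^{m,m-1}}^2\ .
\end{equation}

Suppose $\|U\|_{H^{m,m-1}}\le CY$ on $[0,T']\subset[0,T]$. On $\T$ Sobolev's inequality gives $\int_0^{T'}\|u\|^2_{W^{m-1,\infty}}\lesssim TY^2=\ep^{1-}$. On $\R$ the Strichartz inequality gives, for $I\subset[0,T']$,
$$ \|u\|_{L^4(I,W^{m-1,\infty})}\lesssim Y+\|nu\|_{L^1(I,H^{m-1})}\lesssim Y+Y|I|^{3/4}\|u\|_{L^4(I,W^{m-1,\infty})}\ . $$
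So the left side is $O(Y)$ if $|I|$ is at most a small multiple of $Y^{-4/3}$. Summing over such intervals we get
$$ \int_0^{T'}\|u\|^2_{W^{m-1,\infty}}\,dt\lesssim Y^{4/3}+TY^{8/3}\lesssim\ep^{\frac1{15}-}\ . $$
Now (\ref{gr}), continuity and (F3) finish the proof.

\begin{prop}\label{P1}
Under (\ref{data}) we have $\|e^{|D|/(2h)}U(t)\|_{H^{3,2}}\lesssim Y$ for $0\le t\le T$.
\end{prop}
{\bf Proof:} Let $r(t)=(1-\frac t{2T})/h$, $w_0(\xi)=|\xi|^3e^{r|\xi|}$ and $w=w_0\chi_{\{|\xi|>h\}}$. Put
$$ |\phi|_\sigma=\||\xi|^{-\sigma}w\hat\phi\|_2\ ,\qquad A^2=|u|_0^2+\sum_\pm|n_\pm|_1^2\ ,\qquad B^2=|u|_{-1/2}^2+\sum_\pm|n_\pm|_{1/2}^2\ . $$
We write $\phi=\phi^{lo}+\phi^{hi}$ with a sharp cut at $|\xi|=h/10$. If $w$ is replaced by $w_0\chi_{\{|\xi|>h/10\}}$, then by Lemma \ref{L1} the quantities $A,B$ increase by $O(h^{4-m}Y)$. So they stay below $A_*=A+\ep^{12}$ and $B_*=B+\ep^{12}$. Also $A(0)\le\ep^{12}$.

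It suffices to show that $A\le\ep^2$ on an interval $[0,T']$ implies $A\le\ep^{10}$ there. Indeed, by (F3) the radius $r(t_0)$ persists for a fixed time after any $t_0$ with $A(t_0)\le1$. Since $r$ is strictly decreasing, this justifies both the continuity argument and the differentiations below.

We use (\ref{id}) with $f=w^2$ and $g=w^2/K^2$. Let $\Omega$ be the set where one of $|\xi_1|,|\xi_2|,|K|$ is $\le h/10$ and the other two are $>h$. There $|S|\ge h/2$. We choose $b_\pm$ so that the bracket in (\ref{id}) vanishes on $\Omega$, and put $b_\pm=0$ elsewhere.\\
{\bf Cubic terms:} Suppose all three frequencies exceed $h/10$, and let $\xi_{max},\xi_{min}$ be their largest and smallest modulus. The bracket is bounded by
$$ C\xi_{max}^6e^{r(|\xi_1|+|\xi_2|+|K|)}\lesssim\frac{\xi_{max}}{\xi_{min}^2}\,w_0(\xi_1)w_0(\xi_2)\frac{w_0(K)}{|K|}\ . $$
Two of the frequencies are comparable to $\xi_{max}$, so this region contributes $O(A_*B_*^2)$. In the rest of the complement of $\Omega$ the bracket vanishes unless two frequencies have modulus in $[0.9h,1.1h]$. By Lemma \ref{L1} this part is $O(h^{8-2m})=O(\ep^{24})$.\\
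{\bf The correction:} We estimate $\iint b_\pm\overline{\hat v_1(\xi_1)}\hat v_2(\xi_2)\hat\nu(K)$ for general $v_1,v_2,\nu$. Where $|K|\le h/10$, the mean value theorem gives $|b_\pm|\lesssim w(\xi_1)w(\xi_2)/(h|\xi_1|)$. This part is therefore
\begin{equation}\label{t1}
\lesssim h^{-1}\|\nu\|_{H^1}\min(|v_1|_1|v_2|_0\,,\,|v_1|_0|v_2|_1)\ .
\end{equation}
Where $|\xi_2|\le h/10$ we have
$$ b_\pm=\frac{w(\xi_1)w(K)}{K^2}\Big(1+O\big(\langle\xi_2\rangle/h\big)\Big)=\frac{w(\xi_1)w(K)}{\xi_1K}\Big(1+O\big(\langle\xi_2\rangle/h\big)\Big)\ . $$
The main terms give integrals of pointwise products containing $v_2^{lo}$. Since $\|v_2^{lo}\|_\infty\le\|v_2\|_\infty+Ch^{-1}\|v_2\|_{H^2}$, this part is
\begin{equation}\label{t2}
\lesssim(\|v_2\|_\infty+h^{-1}\|v_2\|_{H^2})\min(|v_1|_0|\nu|_2\,,\,|v_1|_1|\nu|_1)\ .
\end{equation}
The case $|\xi_1|\le h/10$ is symmetric. In particular ${\cal E}=(1+O(Y))A^2$.\\
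{\bf Quartic terms:} Put $\eta(t)=\|u(t)\|_\infty+Y/h$. Clearly
$$ \|nu\|_\infty+h^{-1}\|nu\|_{H^2}\lesssim Y\eta\ ,\qquad\|(|u|^2)_x\|_{H^1}\lesssim Y^2\ . $$
Moreover
$$ |nu|_1+|(|u|^2)_x|_1\lesssim\eta A_*\ . $$
To see this, split both factors. Products of two low parts do not contribute. Products of two high parts give $O(A_*^2)$ by the algebra property, and $A_*\le Y/h$. The product $n^{lo}u^{hi}$ gives $O(h^{-1}YA_*)$. In the remaining products the low factor is $u^{lo}$ or its conjugate, with frequency $\xi'$ say. Moving the weight from the output to the high factor causes a relative error $O(|\xi'|/h)$, so these terms are $O(\eta A_*)$ as in (\ref{t2}).

We insert these bounds into (\ref{t1}),(\ref{t2}) and use $|\phi|_{\sigma+1}\le h^{-1}|\phi|_\sigma$. This gives $|Q|\lesssim\eta^2A_*^2$.\\
{\bf Conclusion:} The time dependence of $f,g$ adds $-B^2/(hT)$ to (\ref{id}). The symbol $\partial_tb_\pm$ obeys the size bounds for $b_\pm$ with an extra factor $\xi_{max}/(hT)$, so it adds $O(A^2/T)$. Since $A_*\le2\ep^2\ll1/(hT)$, the term $A_*B_*^2$ is absorbed up to $O(\ep^{24})$. Thus
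$$ {\cal E}'\le C(\eta^2+T^{-1})({\cal E}+\ep^{24})+C\ep^{24}\ . $$
By Lemma \ref{L1}, $\int_0^T\eta^2\lesssim1+TY^2h^{-2}\lesssim1$. Hence $A^2\lesssim T\ep^{24}$, which proves the claim.

\section{Comparison with periodic solutions}
Let $\tilde U$ be a solution on $\T$ such that
\begin{equation}\label{per}
\tilde U(0)\mbox{ is a trigonometric polynomial of degree }\le2N\mbox{ with coefficients }O(\ep^{1-})\ .
\end{equation}
Let $U$ be the solution on $\R$ with data
\begin{equation}\label{cut}
U(0)=\chi\tilde U(0)\ ,\qquad\chi(x)=(1+e^{x-L}+e^{-x-L})^{-1}\ .
\end{equation}
The function $\chi$ is holomorphic for $|\im x|\le1$, with $|\chi(x)|\lesssim\chi(\re x)$. Since $L^{1/2}\ep=\ep^{2/5}$, both solutions satisfy (\ref{data}).

\begin{prop}\label{P2}
For $0\le t\le T$ we have $\|U(t)-\tilde U(t)\|_{H^{m-2}(|x|<L/4)}\le\exp(-\ep^{-1/30})$.
\end{prop}
{\bf Proof:} The difference $U-\tilde U=(d,d_+,d_-)$ solves
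$$ id_t+d_{xx}=nd+(d_++d_-)\tilde u\ ,\qquad(\partial_t\pm\partial_x)d_\pm=\mp\tfrac12(d\bar u+\tilde u\bar d)_x\ . $$
Put
$$ P=|d|^2+|d_t|^2+\sum_\pm(d_\pm^2+d_{\pm x}^2)\ ,\qquad\mu=\sum_{i\le2}(|\partial_x^iU|+|\partial_x^i\tilde U|)\le1\ . $$
The first equation gives $|d_{xx}|^2\lesssim P$. Differentiating it in $t$, and the second one in $x$, we obtain
\begin{equation}\label{loc}
P_t+J_x\le C\mu(P+|d_x|^2)\ ,\qquad J=2\im(\bar dd_x+\bar d_td_{tx})+\sum_\pm\pm(d_\pm^2+d_{\pm x}^2)\ .
\end{equation}

Let $\sigma=L/(4T)$, $R(t)=L/2-\sigma t$ and
$$ \omega=(1+e^{x-R}+e^{-x-R})^{-1}\ ,\qquad\theta=\omega(1-\omega)\ . $$
Then $\omega_t=-\sigma\theta$, $|\omega_x|\le\theta\le\omega$, $|\theta_x|\le\theta$ and $\int\theta\,dx\lesssim1$. An integration by parts gives $\int\omega|d_x|^2\lesssim\int\omega P$ and $\int\theta|d_x|^2\lesssim\int\theta P$.

To treat $d_{tx}$ let $I_j=(\int\theta|\partial_x^jd_t|^2)^{1/2}$ and $\Lambda=\ep^{-1/6}$. Integration by parts gives $I_j^2\le I_{j-1}(I_{j+1}+I_j)$. So the ratio $I_j/I_{j-1}$ decreases by at most 1 at each step. If $I_1>2\Lambda I_0$, it follows that $I_j\ge\Lambda^{j-1}I_1$ for $1\le j\le\Lambda$. On the other hand $I_j\lesssim j!(2h)^j$ by Prop.\ \ref{P1} and the equation. Taking $j=\lfloor\Lambda/(6h)\rfloor$ we find in either case
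$$ I_1\le2\Lambda I_0+C\Lambda3^{-j}\le2\Lambda I_0+\exp(-\ep^{-1/25})\ . $$

Suppose that ${\cal N}:=\int\omega P\,dx\le\ep^{20}$. Where $\omega\ge1/2$, interpolation with Lemma \ref{L1} on unit intervals shows that $U-\tilde U$ and its first two derivatives are $O(\ep)$. Hence $\mu\le\ep^{1-}$ there. Elsewhere $\omega\le2\theta$. Thus $\omega\mu\le\ep^{1-}\omega+2\theta$, and (\ref{loc}) yields
$$ {\cal N}'\le(C\Lambda-\sigma)\int\theta P+\ep^{1-}{\cal N}+\exp(-\ep^{-1/25})\ . $$
The first term is $\le0$ because $\sigma=\ep^{-1/5}/(4N)$. Moreover ${\cal N}(0)\le e^{-L/4}$ and $T\ep^{1-}=N^C$. Gronwall's inequality gives ${\cal N}\le\exp(-\ep^{-1/26})$, and by continuity this holds on all of $[0,T]$. Since $R\ge L/4$, one more interpolation with Lemma \ref{L1} gives the result.

\section{The resonant system}
Let $\tilde U$ satisfy (\ref{per}), and let $\tilde n_\pm$ have mean zero. The latter property is conserved. The interaction of the modes $\xi_1\ne\xi_2$ of $\tilde u$ with $\tilde n_\pm$ has the phase $K(S\mp1)$. It is resonant exactly if $\xi_1+\xi_2=\pm1$.

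We enumerate the integers as $\xi^{(j)}=(-1)^jj$, $j\in{\bf Z}$. The resonant pairs are then the pairs of neighbours $\xi^{(j)},\xi^{(j+1)}$. Such a pair interacts with the mode $K_j=s_j(2j+1)$ of $\tilde n_{s_j}$, where $s_j=(-1)^{j+1}$. These wave modes and their conjugates are all distinct.

Put $\hbar=1/N$, $g_j=\hbar(j+\frac12)$ and $\tau=\hbar\ep t\in[0,1]$. From now on a prime denotes $d/d\tau$ on functions of $\tau$. We write the Fourier coefficients as
\begin{equation}\label{norm}
\hat{\tilde u}(\xi^{(j)})=\hbar\ep\,a_j(\tau)e^{-ij^2t}\ ,\qquad\hat{\tilde n}_{s_j}(K_j)=\ep\,\overline{c_j(\tau)}e^{-i(2j+1)t}\ .
\end{equation}
The resonant terms of (\ref{Z}) give
\begin{equation}\label{res}
i\hbar a_j'=c_ja_{j+1}+\bar c_{j-1}a_{j-1}\ ,\qquad ic_j'=-g_ja_j\bar a_{j+1}\ .
\end{equation}

All other phases are nonzero integers. Integrating by parts in $t$, we can write the sum of the nonresonant terms as the time derivative of a quadratic expression plus a cubic one. By Lemma \ref{L1} these have size $\ep^{2-}$ and $\ep^{3-}$ in $H^{m-3}$. So after changing $(a_j),(c_j)$ by $O(\ep^{1-})$ in $\ell^2$, we may assume that (\ref{res}) holds up to errors $O(\ep^{1-})$ in $\ell^2$.\\
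{\bf Convention:} Quantities of size $O(\ep^{1-})$ are called negligible, and $\simeq$ means equality up to such a quantity. In this section and the next they are only multiplied by powers of $N$ which do not depend on $p$. We omit them from inequalities.

Define
$$ \rho_j=|a_j|^2\ ,\qquad z_j=c_j\bar a_ja_{j+1}\ ,\qquad M_j=\hbar\sum_{i\le j}\rho_i\ ,\qquad F_j=|c_j|^2/g_j\ . $$
From (\ref{res}) we get $M_\infty'\simeq0$ and the Manley--Rowe relations
\begin{equation}\label{MR}
F_j'\simeq2\im z_j\simeq M_j'\ .
\end{equation}

\begin{lemma}\label{L3}
Let $0\le j_0<N$. Suppose that the only modes present at $t=0$ are $a_j$, $j_0\le j\le N$, and $c_j$, $j_0\le j<N$. Then for $0\le\tau\le1$ the quantities
$$ M_{-1}\ ,\qquad|c_j|^2\ \ (-N\le j<0)\ ,\qquad M_\infty-M_N\ ,\qquad|c_N|^2 $$
are negligible. If $j_0>0$, then $M_{j_0-1}$ and $|c_{j_0-1}|^2$ are negligible as long as
\begin{equation}\label{seal}
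\hbar^{-1/2}\int_0^\tau|a_{j_0}|\,d\tau\le1\ .
\end{equation}
\end{lemma}
{\bf Proof:} For $j<0$ we have $F_j\simeq M_j$ by (\ref{MR}), while $F_j\le0\le M_j$. Likewise $F_N+(M_\infty-M_N)\simeq0$, and both terms are nonnegative. Finally $F_{j_0-1}\simeq M_{j_0-1}$, so that
$$ M_{j_0-1}'\lesssim\hbar^{-1/2}|a_{j_0}|(M_{j_0-1}+\ep^{1-})+\ep^{1-}\ . $$
Gronwall's inequality gives the last claim.

Thus the products $c_Na_{N+1}$ and $c_{j_0-1}a_{j_0-1}$ are negligible, the second under (\ref{seal}) if $j_0>0$. The modes listed in the lemma therefore solve (\ref{res}) with the boundary conditions $a_{j_0-1}=a_{N+1}=0$, up to negligible errors.

\section{The cascade}
\begin{prop}\label{P4}
Let $l\ne k-1$. There are $\kappa\in[0,\frac1{10}]$, $C_1\in(0,1]$ and $\alpha\in(0,1]$, with $\alpha$ at least an absolute constant times $\min(1,|l-k+1|)$, such that the following holds. For every large $N$ there is a solution $\tilde U$ on $\T$ which satisfies (\ref{per}), $\|\tilde U(0)\|_{H^{k,l}}\ge\ep/N$ and
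$$ {\cal G}(\tilde U(t))\ge N^\alpha\|\tilde U(0)\|_{H^{k,l}}\qquad\mbox{for}\quad T_N/2\le t\le T_N:=C_1N^{-2\kappa}T\ . $$
\end{prop}
{\bf Proof:} The data are given by (\ref{norm}), with the modes chosen as in Lemma \ref{L3}.

\medskip\noindent
{\bf Case a:} $l>k-1$.\\
Let $\delta=N^{-\kappa}$ with $\kappa=\min(\kappa_0,\frac25(l+1-k))$. We write $O_\delta(X)$ for a quantity bounded by $C\delta^{-C}X$ with an absolute constant $C$. In Steps 1--5 the constants in $\lesssim$ are absolute as well. The absolute constant $\kappa_0>0$ is so small that all factors $\delta^{-C}$ which occur are at most $\hbar^{-1/100}$. Put
$$ \tau_0=\delta^2/100\ ,\qquad j_0=N-\lceil\delta^3N/5\rceil\ ,\qquad y_j=\hbar(j-N)\ ,\qquad g(y)=1+y+\hbar/2\ , $$
so that $g_j=g(y_j)$.

\medskip\noindent
{\bf Step 1: The limiting flow.} For $0\le\tau\le\tau_0$, $-\delta^3/4\le y\le0$ and $\delta^2/2\le F\le2$ define
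$$ v_0(F)=-\frac{\delta^2}{10\sqrt F}\ ,\qquad v(\tau,y,F)=\frac{\delta^2(v_0(F)+2F\tau)-F\tau^2-y}{\delta^2-\tau}\ . $$
One checks directly that
\begin{equation}\label{v}
v_\tau+vv_y=2F\ ,\qquad|v|\le\sqrt{gF}\ ,\qquad0<v_F\lesssim\partial_Fv_0\ ,\qquad|v_y|\lesssim\delta^{-2}\ .
\end{equation}

Fix $0\le\psi\in C_0^\infty((-2,-1))$ with $\int\psi^2=1$ and let
$$ \Phi_0(\eta)=\delta^2+(1-\delta^2)\int_{-\infty}^{\eta/\delta^5}\psi^2\ . $$
Define $\Phi(\tau,y)=\Phi_0(\eta)$, where
$$ y=\eta(1-\tau/\delta^2)+\tau v_0(\Phi_0(\eta))+\tau^2\Phi_0(\eta)\ . $$
We have $\partial y/\partial\eta\ge\frac12+\tau\,\partial_Fv_0\,\partial_\eta\Phi_0$. So $\Phi$ is smooth, its derivatives up to second order are $O_\delta(1)$, and
$$ 0\le\partial_Fv_0(\Phi)\,\Phi_y\lesssim\lambda(\tau):=(\tau+\delta^6)^{-1}\ . $$
For fixed $\eta$ we have $\partial y/\partial\tau=v_0(\Phi)+2\Phi\tau-\eta/\delta^2=v(\tau,y,\Phi)$. Hence
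\begin{equation}\label{tr}
\Phi_\tau+v(\tau,y,\Phi)\Phi_y=0\ .
\end{equation}
The same formula shows that $|v|\lesssim|v_0|=2F\partial_Fv_0$ at $F=\Phi$ on the support of $\Phi_y$. With $\beta:=v_F+|v|/F$ we therefore get
\begin{equation}\label{ol}
\beta(\tau,y,\Phi)\,\Phi_y+|v_y|\lesssim\lambda\ ,\qquad\int_0^{\tau_0}\lambda\,d\tau\le6\log(1/\delta)\ .
\end{equation}
This logarithmic bound is the reason for choosing a rarefaction wave. Finally
\begin{equation}\label{ends}
\Phi=\delta^2\ \mbox{ for }y\le-\frac{\delta^3}{100}\ ,\qquad\Phi=1\ \mbox{ for }y\ge-\frac{\tau\delta^2}{20}-\frac{\delta^5}2\ .
\end{equation}

Let $E=(gF-v^2/4)^{1/2}$ and $Z(\tau,y,F)=E-iv/2=\sqrt{gF}\,e^{iq}$, where $|q|\le\pi/6$. From $\sin q=-v/(2\sqrt{gF})$ we obtain
\begin{equation}\label{q}
|Z||q_y|\lesssim\lambda\ ,\qquad|Z||q_F|+|q|/|Z|\lesssim\beta\ .
\end{equation}
Moreover $2E_y=(2F-vv_y)/(2E)$ and $iZ_\tau=v_\tau Z/(2E)$. So the first identity in (\ref{v}) reads
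\begin{equation}\label{eik}
2Z\re Z_y-iZ_\tau=0\ .
\end{equation}

\medskip\noindent
{\bf Step 2: Data and bootstrap assumptions.} At $\tau=0$ we prescribe
$$ c_j=\sqrt{g_j\Phi_0(y_j)}\quad(j_0\le j<N)\ ,\qquad a_j=e^{i\vartheta_j}\Big(\frac{\Phi_0(y_j)-\Phi_0(y_{j-1})}\hbar\Big)^{1/2}\quad(j_0\le j\le N)\ , $$
with $\vartheta_{j+1}-\vartheta_j=q(0,y_j,\Phi_0(y_j))$.

We work on an interval $[0,\tau_1]\subset[0,\tau_0]$ on which (\ref{seal}) holds. By section 3 we may then redefine the boundary values as
$$ a_{j_0-1}=a_{N+1}=0\ ,\quad F_{j_0-1}=\delta^2\ ,\quad F_N=1\ ,\quad c_j=\sqrt{g_jF_j}\ \mbox{ for }j=j_0-1,\,N\ . $$
By (\ref{MR}) and Lemma \ref{L3},
\begin{equation}\label{dF}
F_j-F_{j-1}\simeq\hbar\rho_j\qquad(j_0\le j\le N)\ .
\end{equation}
In particular $\delta^2/2\le F_j\le2$.

For $j_0-1\le j\le N$ let $\zeta_j,v_j,q_j,\beta_j$ be the values of $Z,v,q,\beta$ at $(\tau,y_j,F_j)$. It is essential that the true $F_j$ is inserted here, so that $|\zeta_j|=|c_j|$. Define
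$$ e_j=c_ja_{j+1}-\zeta_ja_j\ ,\qquad{\cal D}=\hbar\sum_{j=j_0-1}^N\frac{|e_j|^2}{|c_j|}\ . $$
Initially $|a_j|$ is the quadratic mean of the smooth function $\sqrt{\partial_\eta\Phi_0}$ over $[y_{j-1},y_j]$. Hence $e_j(0)=O_\delta(\hbar)$ and ${\cal D}(0)=O_\delta(\hbar^2)$.

Besides (\ref{seal}) we assume on $[0,\tau_1]$ that
\begin{equation}\label{boot}
|e_j|+|F_j-\Phi(\tau,y_j)|+|\rho_j-\Phi_y(\tau,y_j)|\le\hbar^{1/8}\qquad(j_0-1\le j\le N)\ .
\end{equation}
Both assumptions hold for small $\tau_1$, and we shall improve them. By (\ref{ol}), (\ref{ends}) and the definition of $v$ they imply
\begin{equation}\label{cons}
\rho_j=O_\delta(1)\ ,\qquad\beta_j(\rho_j+\rho_{j+1})\lesssim\lambda\ ,\qquad v_{j_0}\ge\delta/20\ ,\qquad v_{N-1}<0\ .
\end{equation}

\medskip\noindent
{\bf Step 3: The equation for $e_j$.} By definition
$$ c_ja_{j+1}=e_j+\zeta_ja_j\ ,\qquad\bar c_{j-1}a_{j-1}=\bar\zeta_{j-1}a_j-\bar c_{j-1}e_{j-1}/\zeta_{j-1}\ . $$
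Using these identities in (\ref{res}) we get, for $j_0\le j<N$,
\begin{equation}\label{e}
i\hbar e_j'\simeq c_je_{j+1}+\frac{\zeta_j}{\zeta_{j-1}}\bar c_{j-1}e_{j-1}+(\zeta_{j+1}-\zeta_j)e_j+R_ja_j\ ,
\end{equation}
$$ R_j=-\hbar g_j\rho_{j+1}+\zeta_j(\bar\zeta_j-\bar\zeta_{j-1})+\zeta_j(\zeta_{j+1}-\zeta_j)-i\hbar\zeta_j'\ . $$
At the two ends
\begin{align}
i\hbar e_{j_0-1}'&\simeq c_{j_0-1}e_{j_0}+\zeta_{j_0}e_{j_0-1}\ ,\label{eb}\\
i\hbar e_N'&\simeq\frac{\zeta_N}{\zeta_{N-1}}\bar c_{N-1}e_{N-1}+\Big(\bar\zeta_{N-1}+i\hbar\frac{\zeta_N'}{\zeta_N}\Big)e_N\ .\label{et}
\end{align}

Put $w_j=\bar a_je_j$. Then $z_j=\zeta_j\rho_j+w_j$, so for $j_0\le j<N$
\begin{equation}\label{F}
F_j'\simeq-v_j\rho_j+2\im w_j\ ,\qquad|c_j|^2(\rho_{j+1}-\rho_j)=2\re(\bar\zeta_jw_j)+|e_j|^2\ .
\end{equation}
We expand $R_j$ at the point $(\tau,y_j,F_j)$. By (\ref{dF}) and (\ref{F}),
\begin{align*}
\zeta_{j+1}-\zeta_j&=\hbar(Z_y+Z_F\rho_{j+1})+O_\delta(\hbar^2)\ ,\\
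\zeta_j-\zeta_{j-1}&=\hbar(Z_y+Z_F\rho_j)+O_\delta(\hbar^2)\ ,\\
\zeta_j'&\simeq Z_\tau+Z_F(-v\rho_j+2\im w_j)\ .
\end{align*}
The terms with $Z_y$ and $Z_\tau$ cancel by (\ref{eik}). Using $iv=\bar Z-Z$ and $Z\bar Z_F+\bar ZZ_F=g$ we are left with
$$ R_j/\hbar=(ZZ_F-g)(\rho_{j+1}-\rho_j)-2iZ_F\im w_j+O_\delta(\hbar)\ . $$
Now $Z_F=Z(\frac1{2F}+iq_F)$. So (\ref{q}) gives $Z_F=g/(2|Z|)+O(\beta)$ and $ZZ_F-g=-g/2+O(|Z|\beta)$. Together with (\ref{F}) this yields
\begin{equation}\label{R}
R_j/\hbar=-\frac{g_j}{|c_j|}w_j+O(\beta_j|w_j|)+O_\delta(|e_j|^2+\hbar)\ .
\end{equation}
The first term would be too large for Gronwall's inequality. But its contribution to $R_ja_j$ is a real multiple of $e_j$, and therefore does not change $|e_j|$.

\medskip\noindent
{\bf Step 4: The modulated energy.} We have
$$ {\cal D}'=\sum_j\frac{2\im(\bar e_j\,i\hbar e_j')}{|c_j|}-\hbar\sum_j\frac{F_j'}{2F_j}\frac{|e_j|^2}{|c_j|}\ . $$
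The second sum is $O(\lambda{\cal D})$ by (\ref{F}), (\ref{boot}) and (\ref{cons}). In the first sum, the two terms which couple $e_j$ and $e_{j+1}$ add up to
$$ \frac2{|c_j|}\im\Big(c_j\bar e_je_{j+1}+e^{i(q_{j+1}-q_j)}\bar c_je_j\bar e_{j+1}\Big)\le2|q_{j+1}-q_j||e_j||e_{j+1}|\ . $$
By (\ref{q}), (\ref{dF}) and (\ref{cons}) we have $|c_j|\sim|c_{j+1}|$ and
$$ |c_j||q_{j+1}-q_j|+|v_{j+1}-v_j|\lesssim\hbar\lambda\ . $$
So these terms contribute $O(\lambda{\cal D})$, and so do the terms with $\zeta_{j+1}-\zeta_j$ in (\ref{e}). By (\ref{R}),
$$ |\im(\bar e_jR_ja_j)|=|\im(R_j\bar w_j)|\le C\hbar\lambda|e_j|^2+O_\delta(\hbar^2)|e_j|\ , $$
which contributes $O(\lambda{\cal D})+O_\delta(\hbar^2)$.

The diagonal term in (\ref{et}) gives $v_{N-1}|e_N|^2/c_N\le0$, since $|\zeta_N|$ is constant. The one in (\ref{eb}) gives $-v_{j_0}c_{j_0-1}\rho_{j_0}\le-\delta^2\rho_{j_0}/40$. Altogether
$$ {\cal D}'+\frac{\delta^2}{40}\rho_{j_0}\le C\lambda{\cal D}+O_\delta(\hbar^2)\ . $$
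By (\ref{ol}) the Gronwall factor is $\delta^{-6C}$. Hence
\begin{equation}\label{D}
\sup_{[0,\tau_1]}{\cal D}+\int_0^{\tau_1}\rho_{j_0}\,d\tau=O_\delta(\hbar^2)\ .
\end{equation}

\medskip\noindent
{\bf Step 5: Closing the bootstrap.} By (\ref{D}), the left side of (\ref{seal}) and each $|e_j|$ are $O_\delta(\hbar^{1/2})$. By (\ref{F}) the same holds for $\rho_{j+1}-\rho_j$.

The difference $\Delta_j=F_j-\Phi(\tau,y_j)$ vanishes for $j=j_0-1$ and $j=N$, and is negligible at $\tau=0$. Suppose it has a positive maximum at $j$. Then (\ref{dF}) gives
$$ \rho_{j+1}-O_\delta(\hbar)\le\Phi_y(\tau,y_j)\le\rho_j+O_\delta(\hbar)\ , $$
so that $\rho_j=\Phi_y(\tau,y_j)+O_\delta(\hbar^{1/2})$. From (\ref{F}), (\ref{tr}) and $v_F>0$ we get
$$ \Delta_j'=-\big(v(\tau,y_j,F_j)-v(\tau,y_j,\Phi)\big)\Phi_y+O_\delta(\hbar^{1/2})\le O_\delta(\hbar^{1/2})\ . $$
A negative minimum is treated in the same way. Hence $\max_j|\Delta_j|=O_\delta(\hbar^{1/2})$.

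Now take a block of $\lfloor\hbar^{-2/3}\rfloor$ consecutive indices in $[j_0,N]$ which contains $j$. By (\ref{dF}) and the bound on $\Delta$, the mean of $\rho$ over the block is $\Phi_y(\tau,y_j)+O_\delta(\hbar^{1/6})$. By (\ref{F}), (\ref{D}) and Schwarz' inequality, the oscillation of $\rho$ on the block is at most
$$ O_\delta(1)\,\hbar^{-1/3}\Big(\sum_i|e_i|^2\Big)^{1/2}=O_\delta(\hbar^{1/6})\ . $$
So the left side of (\ref{boot}) is $O_\delta(\hbar^{1/6})\ll\hbar^{1/8}$. By continuity (\ref{seal}) and (\ref{boot}) hold on $[0,\tau_0]$.

\medskip\noindent
{\bf Step 6: The norms.} Initially $F_j\simeq\delta^2$ for all but $O(\delta^5N)$ of the $O(\delta^3N)$ indices. By the choice of $\kappa$,
$$ \|\tilde U(0)\|_{H^{k,l}}^2\lesssim\ep^2(N^{2k-1}+\delta^5N^{2l+1})\lesssim\ep^2\delta^5N^{2l+1}\ . $$
For $\tau_0/2\le\tau\le\tau_0$, (\ref{ends}) and (\ref{boot}) show that $F_j\ge1/2$ for $\gtrsim\delta^4N$ indices. The coefficient of $\tilde n$ at frequency $K_j$ is made up of $c_j$ and $c_{-1-j}$, and $|c_{-1-j}|^2$ is negligible by Lemma \ref{L3}. Thus
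$$ \|\tilde n\|_{H^l}^2\gtrsim\ep^2\delta^4N^{2l+1}\ . $$
This is the claim with $\alpha=\kappa/3$ and $C_1=1/100$.

\medskip\noindent
{\bf Case b:} $l<k-1$.\\
Here a virial identity suffices. Take $j_0=0$ and the data $a_0=\hbar^{-1/2}$, $a_j=0$ for $j>0$, $c_j=\sqrt{g_j}$ for $0\le j<N$. Then $F_j\simeq M_j$ for $0\le j<N$, and $M_N\simeq1$. In particular $|c_j|\le1$.

The weighted mass $W=\hbar\sum_{j=0}^NN^{3j/N}\rho_j$ satisfies $W(0)\simeq1$ and, by (\ref{MR}), $W'\le CW\log N$. So there is an absolute constant $\tau_0\in(0,1]$ such that $W\le N$, and hence $\rho_N\le1/N$, for $\tau\le\tau_0$.

Let $X=\hbar^2\sum_{j=0}^Nj\rho_j$ and $P=-2\hbar\sum_{j=0}^{N-1}\im z_j$. Then $X'\simeq P$ and $X(0)\simeq P(0)\simeq0$. With $r_j=c_{j-1}c_j\bar a_{j-1}a_{j+1}$, (\ref{res}) gives
$$ i\hbar z_j'\simeq g_j\big(M_j(\rho_j-\rho_{j+1})-\hbar\rho_j\rho_{j+1}\big)+r_{j+1}-r_j\ , $$
and $r_0\simeq r_N\simeq0$. Put $G_j=(M_j+M_{j-1})\rho_j$, so that $\hbar G_j=M_j^2-M_{j-1}^2$. Then
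$$ 2M_j(\rho_j-\rho_{j+1})-2\hbar\rho_j\rho_{j+1}=G_j-G_{j+1}+\hbar(\rho_j-\rho_{j+1})^2\ . $$
Summation by parts yields
$$ P'\ge\sum_{j=0}^{N-1}g_j(G_j-G_{j+1})\ge\frac\hbar2\sum_{j=0}^NG_j-G_N\ge\frac12-2\rho_N\ge\frac14\ . $$
Thus $X\gtrsim1$ for $\tau_0/2\le\tau\le\tau_0$. Since $2k>1$, Jensen's inequality gives $\|\tilde u\|_{H^k}^2\gtrsim\ep^2N^{2k-1}$ at these times. On the other hand $\|\tilde U(0)\|_{H^{k,l}}^2\lesssim\ep^2N^{2l+1}$. This is the claim with $\kappa=0$, $C_1=\tau_0$ and $\alpha=\frac12\min(1,k-l-1)$.

In both cases $\|\tilde u(0)\|_2\sim\ep N^{-1/2}$, which gives the lower bound on the data.

\section{The superposition process}
Let $\tilde U$ be the solution of Prop.\ \ref{P4}, and let $U_N$ be the solution on $\R$ with the data (\ref{cut}). Put $\nu_N=L^{1/2}\|\tilde U(0)\|_{H^{k,l}(\T)}$, so that $\ep^{2/5}/N\le\nu_N\le\ep^{\frac25-}$.

Let $\phi_i=\phi(\cdot-2\pi i)$, $i\in{\bf Z}$, be a partition of unity with $\phi\in C_0^\infty$. For every real $s$ one has $\|f\|_{H^s(\R)}^2\sim\sum_i\|\phi_if\|_{H^s(\R)}^2$, and $\|\phi f\|_{H^s(\R)}\sim\|f\|_{H^s(\T)}$ for periodic $f$. With Prop.\ \ref{P2} this gives
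$$ \|U_N(0)\|_{H^{k,l}}\lesssim\nu_N\ ,\qquad{\cal G}(U_N(t))\gtrsim N^\alpha\nu_N\quad\mbox{for }T_N/2\le t\le T_N\ . $$
By Lemma \ref{L1} the nonlinear terms in (\ref{Z}) have size $\ep^{\frac45-}\le\nu_N$ in $H^{m-1}$. Hence also $\|U_N(t)\|_{H^{k,l}}\lesssim(1+t)\nu_N$ for $0\le t\le T_N$.

\begin{lemma}\label{L5}
Let $V,W$ be $H^\infty$-solutions on $\R$ and $T'<\infty$. Let $U^X$ be the solution with data $V(0)+W(0,\cdot-X)$. Then, as $X\to\infty$ and uniformly on $[0,T']$,
$$ U^X-V-W(\cdot-X)\to0\quad\mbox{in every }H^s\ . $$
Moreover ${\cal G}(U^X)^2\to{\cal G}(V)^2+{\cal G}(W)^2$ uniformly on $[0,T']$, and the same holds for the $H^{k,l}$-norm.
\end{lemma}
{\bf Proof:} The orbits of $V,W$ and of their time derivatives over $[0,T']$ are compact in every $H^s$. So products of components of $V$ and $W(\cdot-X)$ tend to 0 in $C^1([0,T'],H^s)$. Thus $V+W(\cdot-X)$ solves (\ref{Z}) up to errors which tend to 0 in these spaces.

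By (F2), $U^X$ is bounded in every $H^s$ uniformly in $X$. We apply the computation (\ref{loc}) to the difference, without a weight and with these errors added. Gronwall's inequality shows that the difference tends to 0 in $L^2$, and interpolation gives convergence in every $H^s$. Finally the scalar products of $V$ and $W(\cdot-X)$ tend to 0 uniformly, again by compactness.

We apply the lemma repeatedly to $\lfloor N^{-\alpha}\nu_N^{-2}\rfloor\ge1$ copies of $U_N$. This gives an $H^\infty$-solution $W_N$ with
\begin{align}
\|W_N(t)\|_{H^{k,l}}&\lesssim(1+t)N^{-\alpha/2}&&\mbox{for }0\le t\le T_N\ ,\label{W1}\\
{\cal G}(W_N(t))&\gtrsim N^{\alpha/2}&&\mbox{for }T_N/2\le t\le T_N\ .\label{W2}
\end{align}
Recall that $T_N=C_1N^{p+1-2\kappa}$ is a power of $N$.

\begin{theorem}\label{main}
Let $k\ge0$, $l\ge-1/2$ and $l\ne k-1$. Put $\gamma=c\min(1,|l-k+1|)$, where $c>0$ is a small constant depending only on an upper bound for $k$ and $l$.\\
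a) There is a dense set of data in $H^{k,l}(\R)$ for which the solution of the Zakharov system (\ref{Z}) belongs to $C^0([0,\infty),H^{k,l})$ and satisfies, for all sufficiently large $t$,
\begin{equation}\label{growth}
\|n(t)\|_{H^l}>t^\gamma\quad\mbox{if }l>k-1\ ,\qquad\|u(t)\|_{H^k}>t^\gamma\quad\mbox{if }l<k-1\ .
\end{equation}
b) For all data in a dense $G_\delta$-subset of $H^{k,l}(\R)$, (\ref{growth}) holds along a sequence $t_i\to\infty$. Here the norms are allowed to be infinite if $(k,l)$ lies outside the range of well-posedness.
\end{theorem}
{\bf Proof:} Fix $b>1$ with $b^{p+1}<2$ and let $N_i=\lfloor b^i\rfloor$. For $i\ge i_0$, $i_0$ large, we have $T_{N_i}\le T_{N_{i+1}}\le2T_{N_i}$. So the intervals $[T_{N_i}/2,T_{N_i}]$ cover a half line.

Let $V_{i_0-1}$ be any $H^\infty$-solution. Inductively let $V_i$ be the solution with data $V_{i-1}(0)+W_{N_i}(0,\cdot-X_i)$. By Lemma \ref{L5} we can choose $X_i$ so large that on $[0,T_{N_i}]$
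$$ \|V_i-V_{i-1}-W_{N_i}(\cdot-X_i)\|_{H^{k,l}}\le2^{-i}\ ,\qquad{\cal G}(V_i)^2\ge{\cal G}(V_{i-1})^2+{\cal G}(W_{N_i})^2-2^{-i}\ . $$
By (\ref{W1}) the sequence $V_i$ converges in $H^{k,l}$, uniformly on bounded time intervals. By (F1) the limit $V$ is the solution with data $V(0)$. Moreover
$$ \|V(0)-V_{i_0-1}(0)\|_{H^{k,l}}\lesssim\sum_{i\ge i_0}N_i^{-\alpha/2}\ , $$
which is arbitrarily small for large $i_0$. So the data obtained in this way are dense.

For $T_{N_i}/2\le t\le T_{N_i}$ we get from (\ref{W2})
$$ {\cal G}(V(t))^2\ge{\cal G}(W_{N_i}(t))^2-2\gtrsim N_i^\alpha\ge t^{\alpha/(p+1)}\ . $$
This proves a) for any $\gamma\le\alpha/(3p+3)$. Recall that $p$ depends only on $m$.

The functional ${\cal G}$ is lower semicontinuous in $(u,n)\in L^2\times H^{-1/2}$. By (F1), the set of data such that ${\cal G}(U(t))>t^\gamma$ for some $t>i$ is therefore open in $H^{k,l}$. It is dense by a). Baire's theorem gives b).

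Taking $l=0$ and $m=100$, and using (\ref{Pe}) for the upper bound, we obtain
\begin{theorem}\label{cor}
For $9/10<s<1$ let $\gamma(s)$ be the infimum of all $\beta$ such that every solution with data $(u,n,n_t)(0)\in H^s(\R)\times L^2(\R)\times\dot H^{-1}(\R)$ satisfies $\|n(t)\|_{L^2}=O(t^\beta)$ as $t\to\infty$. Then, with an absolute constant $c>0$,
$$ c\,(1-s)\le\gamma(s)\le\frac{1-s}{5s-\frac92}\ . $$
The lower bound remains true if the data are restricted to an arbitrarily small ball.
\end{theorem}
{\bf Remark:} For $k\ge1$, $l\ge0$ the solutions of Theorem \ref{main} have finite energy and are bounded in $H^{1,0}$. Their growth is then an exchange of energy between $u$ and $n$ at higher and higher frequencies. The data have no prescribed rate of decay in $x$, and we do not determine the best value of $\gamma$. On the line $l=k-1$ the cascade leaves the norm essentially unchanged, by (\ref{MR}). Whether all solutions are bounded there for $k\ne1$ is not decided by our argument.

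\end{document}
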